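\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\EE}{\mathbb E}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ts}{\rightsquigarrow}
\newcommand{\cH}{\mathcal H}
\newcommand{\bH}{\mathbf H}
\newcommand{\cS}{\mathcal S}
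\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\sL}{\mathsf L}
\newcommand{\sB}{\mathsf B}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Scaling limit of the integer-valued membrane model]{Scaling limit of the integer-valued membrane model in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The integer-valued membrane model, or Laplacian roughening model, is a random surface with integer heights whose energy is the squared norm of the discrete Laplacian. On $\Z^2$ and at high temperature its fluctuations were recently shown to have the same order as those of the real-valued model, but its scaling limit was not known. We prove that at every fixed, sufficiently high temperature the rescaled surface converges, on every bounded Lipschitz domain, to the Gaussian field of a clamped elastic plate. The plate is strictly stiffer than the one obtained from real heights. We also find the limit law of the maximum. Our covariance bounds use one inequality from Vanderbei's random walk representation. The main new step shows that the integer-valued field is at bounded distance from a real-valued field with a uniformly convex energy.
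\end{abstract}
\maketitle

\section{Introduction}
This article concerns the integer-valued membrane model (IVMM) on the square lattice. Given a finite set $\Lambda\subset\Z^2$ and an inverse temperature $\beta>0$, it is the random function $m:\Z^2\to\Z$ which vanishes outside $\Lambda$ and has law
\begin{equation}\label{eq:model}
\prob_\Lambda(m):=\frac1{Z_\Lambda}\exp\Big(-\frac\beta2\sum_{x\in\Z^2}(\Delta m_x)^2\Big),\qquad \Delta f_x:=\sum_{y\sim x}(f_y-f_x).
\end{equation}
\citet{Nelson} proposed such surfaces as a dual description of the defects which melt a two-dimensional crystal. High temperature for the surface corresponds to the solid phase. The model has since been simulated extensively, see for instance \citet{JK}.

With real heights the same energy defines the membrane model (MM), a Gaussian field which is well understood. Sharp estimates for its covariance in $d=2,3$ are due to \citet{MS}, and its scaling limit was found by \citet{CDH19}. \citet{Thoma} treated real heights with a uniformly convex potential of the Laplacian. The rigorous study of \eqref{eq:model} is very recent. \citet{CDH26} proved that in a box of side $N$ and for small $\beta$ the height at the centre has variance of order $N^2/\beta$. More precisely, for $\beta<\beta_\eps$ the logarithm of every Laplace transform lies between $(1+\eps)^{-1}$ and $1$ times its value for the MM. At a fixed temperature this leaves a gap. It does not show that the rescaled field converges, nor that its limit points are Gaussian.

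For the integer-valued free field the corresponding gap stayed open for four decades. Delocalisation at high temperature was proved by \citet{FS}, and the Gaussian limit on the torus and in infinite volume by \citet{BPR}, through a long renormalisation group analysis. The membrane brings further difficulties. Its interaction is not ferromagnetic, the bilaplacian has no maximum principle, and the slopes are quantised as well as the heights.

We determine the scaling limit of \eqref{eq:model} at fixed small $\beta$, with zero boundary conditions. To control the covariance we use one inequality from the random walk formula of \citet{Vanderbei}, through which \citet{CDHR} studied the MM on trees. The main step is a multiscale argument that trades the integer constraint for a small convex perturbation of the energy, and we then homogenise the perturbed field. The results are stated in the next section, which ends with a discussion of the method and of what remains open.

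\section{Main results}
\subsection{The model}
Functions on $\Lambda$ are always extended by zero. Let $\nabla_if(x):=f(x+e_i)-f(x)$ and let $Df:=(\nabla_i\nabla_jf)_{i,j=1,2}$ be the discrete Hessian. It takes values in $\cH:=\ell^2(\Z^2;\R^{2\times2})$. Summation by parts gives $D^*D=\Delta^2$, so that
\[
\|Df\|=\|\Delta f\|\le8\|f\|.
\]
We write $A:=(\Delta^2(x,y))_{x,y\in\Lambda}$. Its inverse $G_\Lambda$ is the covariance of the MM at $\beta=1$. We call $\Lambda$ \emph{admissible} if it is finite and its complement is a union of translates of $\{0,1\}^2$.

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. Its discretisation
\[
\Lambda_N:=\{x\in\Z^2:\ x+\{-1,0,1\}^2\subset N\Omega\}
\]
is admissible. For $m$ with law $\prob_{\Lambda_N}$ we put
\[
h_N(x/N):=\frac{\sqrt\beta}{N}\,m_x,\qquad x\in\Z^2,
\]
and we extend $h_N$ to $\R^2$ by bilinear interpolation.

For a positive quartic form $q$ on $\R^2$ let $\cE_q(u):=(2\pi)^{-2}\int q(\xi)|\hat u(\xi)|^2\dd\xi$. The \emph{clamped plate field} $h^q$ is the centred Gaussian field on $\Omega$, extended by zero, with
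\begin{equation}\label{eq:plate}
\Var\Big(\int gh^q\Big)=\Sigma_q(g):=\sup_{u\in H^2_0(\Omega)}\Big(2\int gu-\cE_q(u)\Big),\qquad g\in C_c^\infty(\Omega).
\end{equation}
For $q_0(\xi):=(\xi_1^2+\xi_2^2)^2$ this is the continuum membrane model, the scaling limit of the MM.

\subsection{Main results}
Our main theorem identifies the limit at fixed temperature.

\begin{theorem}\label{thm:limit}
There are $\beta_0,c>0$ with the following property. For every $\beta\le\beta_0$ there is a quartic form
\[
q_\beta(\xi)=a_\beta(\xi_1^2+\xi_2^2)^2+b_\beta\,\xi_1^2\xi_2^2
\]
such that, for every bounded Lipschitz domain $\Omega$ and every $\alpha\in(0,1)$, the field $h_N$ converges in law to $h^{q_\beta}$ in the $\alpha$-H\"older norm. Moreover
\begin{equation}\label{eq:qbounds}
(1+\e^{-2\pi^2/\beta})\,q_0\le q_\beta\le(1+\e^{-c/\beta})\,q_0 .
\end{equation}
\end{theorem}

The limiting covariance is thus the clamped Green's function of $a_\beta(\partial_1^2+\partial_2^2)^2+b_\beta\partial_1^2\partial_2^2$. By \eqref{eq:qbounds} the integer constraint stays visible in the limit. It lowers the maximum at leading order.

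\begin{theorem}\label{thm:max}
For $\beta\le\beta_0$ the variable $\sqrt\beta N^{-1}\max_{x\in\Z^2}m_x$ converges to $\max h^{q_\beta}$, in law and with all moments. Furthermore
\[
\E[\max h^{q_\beta}]\le(1+\e^{-2\pi^2/\beta})^{-1/2}\,\E[\max h^{q_0}].
\]
\end{theorem}

Both results rest on a comparison which holds in finite volume and involves no rescaling. Fix $s:=1/320$. Since $0<A\le64$, the matrix
\[
\widetilde A:=A(I-sA)^{-1}\qquad\text{satisfies}\qquad A\le\widetilde A\le\tfrac54A,\qquad \widetilde A^{-1}=G_\Lambda-sI.
\]

\begin{theorem}\label{thm:convex}
There are absolute constants $\beta_0,c,C>0$ with the following property. For $\beta\le\beta_0$ and admissible $\Lambda$ there is an even function $V\in C^2(\R^\Lambda)$ with
\[
|V''(\vr)[\psi,\psi]|\le\e^{-c/\beta}\|\Delta\psi\|^2,\qquad \vr,\psi\in\R^\Lambda,
\]
such that the probability measure $\nu(\dd\vr)\propto\exp(-\frac12\la\vr,\widetilde A\vr\ra+V(\vr))\,\dd\vr$ satisfies
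\begin{equation}\label{eq:close}
\Big|\E_\Lambda\big[\Phi(\sqrt\beta\,m)\big]-\int\Phi\,\dd\nu\Big|\le C\sum_{x\in\Lambda}\|\partial_x\Phi\|_\infty
\end{equation}
for every bounded $\Phi\in C^1(\R^\Lambda)$.
\end{theorem}

\begin{remark}
No constant has been optimised, and the $\beta_0$ given by the proof is very small. We make no claim about temperatures close to a roughening transition.
\end{remark}

\subsection{Discussion}
\begin{itemize}[leftmargin=*]
\item As in \citet{CDHR}, we write the clamped covariance as a weighted local time minus a boundary term. We use only the sign of that term, given by the positivity of Vanderbei's excursion operator. This needs no regularity of the boundary. It reduces our quantitative bounds on $G_\Lambda$ to an eigenfunction computation in a box. These bounds are used for tightness, for compactness in the homogenisation, and for the error made at each scale in Theorem~\ref{thm:convex}.

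\item Several ingredients of Theorem~\ref{thm:convex} are known. Spin waves go back to \citet{FS}, and the use of affine functions for the membrane is due to \citet{CDH26}. The initial smoothing appears in \citet{BPR}. Small and large polymers, and neutral and charged parts, come from \citet{BY} and \citet{DH}. What appears to be new is that no scale of the field is ever integrated out. Neutral terms are left in the reference measure, which stays uniformly convex. Each charged term is averaged over only three directions, with respect to that measure. As a result there is no coupling constant to tune and no large field problem, and the boundary needs almost no extra work.

\item Passing from a convex energy to a Gaussian limit by homogenisation is the strategy of \citet{NS} and \citet{GOS}. Their theorems and that of \citet{Thoma} do not cover our many-body potential. We give a direct proof, using a form of the stochastic two-scale convergence of \citet{BMW}.

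\item The symmetries of $\Z^2$ do not force a quartic form to be isotropic. We expect that $b_\beta>0$ for small $\beta$, so that the limit is not rotation invariant, but we do not prove this.
\end{itemize}

\subsection*{Structure of the article}
Section~\ref{sec:rw} contains the random walk representation and the bounds derived from it. Theorem~\ref{thm:limit} is proved in Section~\ref{sec:limit}, assuming Lemma~\ref{lem:structure}, which is a more detailed version of Theorem~\ref{thm:convex}. Theorem~\ref{thm:max} follows in Section~\ref{sec:max}. Section~\ref{sec:rg} proves Theorem~\ref{thm:convex} and Lemma~\ref{lem:structure}, and uses no result of Sections~\ref{sec:limit} and~\ref{sec:max}.

\subsection*{Notation}
We write $\|\cdot\|$ for $\ell^2$ norms and operator norms, and $B(z,r)$ for the closed ball of $\Z^2$ in the supremum distance $|x-y|$. Primes on a functional denote its derivatives, and $p:p'$ is the scalar product of matrices. We set $\delta:=\sqrt\beta$ and assume $\beta\le1$. The constants $C,c$ may change from line to line. In Sections~\ref{sec:limit} and~\ref{sec:max} they may depend on anything except $N$, apart from the $c$ in $\e^{-c/\beta}$. Elsewhere they are absolute.

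\section{A random walk representation and bounds on the covariance}\label{sec:rw}
Let $(S_k)$ be the simple random walk on $\Z^2$, with transition matrix $P$, so that $\Delta=4(P-I)$. Let $\tau_0<\tau_1<\dots$ be the times $k\ge0$ at which it is outside $\Lambda$, and let $\partial\Lambda$ be the outer vertex boundary. For $x,y\in\Lambda$ and $z,z'\in\partial\Lambda$ define
\begin{gather*}
\Gamma(x,y):=\E_x\Big[\sum_{k<\tau_0}\one_{[S_k=y]}\Big],\qquad
\overline G_\Lambda(x,y):=\E_x\Big[\sum_{k<\tau_0}(k+1)\one_{[S_k=y]}\Big],\\
J(x,z):=\prob_x(S_{\tau_0}=z),\qquad Q(z,z'):=\E_z\big[(\tau_1-1)\one_{[S_{\tau_1}=z']}\big].
\end{gather*}
The next identity is the formula of \citet{Vanderbei} in the form used by \citet{CDHR}. We include a short derivation.

\begin{lemma}\label{lem:rw}
We have $Q\ge0$ and $16\,G_\Lambda=\overline G_\Lambda-\Gamma J(I+Q)^{-1}J^*\Gamma$. In particular $16\,G_\Lambda\le\overline G_\Lambda$ as quadratic forms.
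\end{lemma}
\begin{proof}
The Markov property gives $\overline G_\Lambda=\Gamma^2$. By reversibility, $J(x,z)=\sum_yP(z,y)\Gamma(y,x)$ is the expected number of visits to $x$ during an excursion from $z$. Hence $Q=J^*J$. For $f\in\R^\Lambda$ write $f=\Gamma\eta$. Then $(P-I)f$ equals $-\eta$ on $\Lambda$, equals $J^*\eta$ on $\partial\Lambda$, and vanishes elsewhere. Therefore $A=16\,\Gamma^{-1}(I+JJ^*)\Gamma^{-1}$. Now use $(I+JJ^*)^{-1}=I-J(I+J^*J)^{-1}J^*$.
\end{proof}

\begin{lemma}\label{lem:G}
Let $\Lambda\subset B(z,r)$ with $r\ge1$ an integer. For $f\in\R^\Lambda$,
\begin{equation}\label{eq:poincare}
\|f\|\le Cr^2\|Df\|,\qquad \|\nabla f\|\le Cr\|Df\|.
\end{equation}
For $x,y\in\Z^2$ and $\alpha\in(0,1)$,
\begin{equation}\label{eq:incr}
G_\Lambda(x,x)-2G_\Lambda(x,y)+G_\Lambda(y,y)\le C_\alpha r^2(|x-y|/r)^{2\alpha}.
\end{equation}
\end{lemma}
\begin{proof}
The quantity $\la g,G_\Lambda g\ra=\sup_{f\in\R^\Lambda}(2\la g,f\ra-\|Df\|^2)$ increases with $\Lambda$. So we may take $\Lambda=B(z,r)$ and, by Lemma~\ref{lem:rw}, replace $G_\Lambda$ by $\overline G_\Lambda$. The normalised eigenfunctions of $\overline G_\Lambda$ are products of sines $u_j$, $j\in\{1,\dots,2r+1\}^2$, with eigenvalues at most $Cr^4|j|^{-4}$. This gives the first bound in \eqref{eq:poincare}. The second follows from $\|\nabla f\|^2=-\la f,\Delta f\ra$. Finally $|u_j(x)-u_j(y)|\le Cr^{-1}(|j||x-y|/r)^\alpha$ and $\sum_j|j|^{2\alpha-4}<\infty$, which gives \eqref{eq:incr}.
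\end{proof}

These bounds carry over to integer heights. The first inequality below is standard.

\begin{lemma}\label{lem:dom}
For $g\in\R^\Lambda$,
\[
\E_\Lambda\big[\e^{\la g,\delta m\ra}\big]\le\e^{\la g,G_\Lambda g\ra/2},\qquad
\E_\Lambda\big[\la g,\delta m\ra^2\big]\le(1-\e^{-2\pi^2/\beta})\la g,G_\Lambda g\ra.
\]
\end{lemma}
\begin{proof}
The discrete Gaussian law on a Euclidean lattice gives $y$ a probability proportional to $\e^{-\|y\|^2/2}$. Its Laplace transform can only decrease when one passes to a sublattice (\citealp[Proposition~4.3]{RSD}; see also \citealp[Appendix~C]{AHPS}). The field $\delta\Delta m$ is discrete Gaussian on a sublattice of $(\delta\Z)^{\Lambda\cup\partial\Lambda}$. Put $v:=\Delta G_\Lambda g$, so that $\la g,m\ra=\la v,\Delta m\ra$ and $\|v\|^2=\la g,G_\Lambda g\ra$. Let $Z$ and $Z^*$ be discrete Gaussian on $\delta\Z$ and on $2\pi\delta^{-1}\Z$. Then, by Poisson summation,
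\[
\E_\Lambda\big[\e^{t\la g,\delta m\ra}\big]\le\prod_x\E\big[\e^{tv_xZ}\big]=\prod_x\e^{t^2v_x^2/2}\,\E[\cos(tv_xZ^*)].
\]
Taking $t=1$ gives the first claim. The second follows on letting $t\to0$, because $\E[(Z^*)^2]\ge\e^{-2\pi^2/\beta}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:limit}}\label{sec:limit}
We need to know that the potential in Theorem~\ref{thm:convex} is local and does not depend on $\Lambda$ in the bulk. Set
\[
M:=63^2,\qquad \ell:=16M,\qquad r_k:=\ell^k.
\]
A \emph{grid} is a sequence $\sigma=(\sigma_k)_{k\ge0}$ with $\sigma_k\in\Z^2/r_k\Z^2$ and $\sigma_{k+1}\equiv\sigma_k$ modulo $r_k$. Grids form a compact group. Translations of $\Z^2$ act on it, ergodically for the Haar measure.

\begin{lemma}\label{lem:structure}
Let $\beta\le\beta_0$, let $\Lambda$ be admissible and let $\sigma$ be a grid. Then Theorem~\ref{thm:convex} holds with $V(\vr)=\sum_{k\ge0}U_{k,\Lambda}(D\vr)$, where the functions $U_{k,\Lambda}:\cH\to\R$ depend on $\sigma$ only through $\sigma_k$ and have the following properties.
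\begin{enumerate}[label=(\alph*)]
\item $U_{k,\Lambda}$ is even and $\|U_{k,\Lambda}''\|\le2^{-k}\e^{-c/\beta}$ everywhere.
\item $U_{k,\Lambda}=\sum_zU_{k,\Lambda,z}$, where $z$ runs over the sites such that $B(z,42r_k)$ meets $\Lambda$. The term $U_{k,\Lambda,z}$ depends only on the coordinates in this ball. Its derivatives of order at most three are bounded uniformly in $\Lambda$, $z$ and $\sigma$.
\item If $B(z,42r_k)\subset\Lambda$, then $U_{k,\Lambda,z}=U_{k,z}$ does not depend on $\Lambda$. It is unchanged when $z$, $\sigma$ and its argument are translated together.
\end{enumerate}
\end{lemma}

The proof is in Section~\ref{sec:rg}. In the present section $\sigma$ is random and Haar distributed. We write $\nu_N$ for the resulting measure on $\R^{\Lambda_N}$.

\subsection{A fixed point equation for the Hessian}
Let $\Pi_N:=DG_{\Lambda_N}D^*$ be the orthogonal projection of $\cH$ onto $D\R^{\Lambda_N}$. Let $\one_N$ be the indicator of the sites within distance $2$ of $\Lambda_N$, so that $\Pi_N=\Pi_N\one_N$. Expanding $\widetilde A=\sum_{n\ge0}s^nA^{n+1}$, we see that under $\nu_N$ the field $\eta=D\vr$ has a density proportional to $\exp(-\frac12\|\eta\|^2+U_N(\eta))$ on the range of $\Pi_N$. Here
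\[
U_N:=\sum_{k\ge0}U_N^k,\qquad U_N^k(\eta):=U_{k,\Lambda_N}(\eta)-\tfrac12\big\la\eta,(sD\one_{\Lambda_N}D^*)^{k+1}\eta\big\ra .
\]
After decreasing $\beta_0$ we have
\begin{equation}\label{eq:ck}
(U_N^k)'(0)=0,\qquad\|(U_N^k)''\|\le c_k:=2^{-k}\e^{-c/\beta}+5^{-k-1},\qquad\sum_kc_k\le\tfrac13.
\end{equation}

Let $\omega(t,x)\in\R^{2\times2}$, for $t\in\R$ and $x\in\Z^2$, have independent entries, independent of $\sigma$. Each entry is a stationary Ornstein--Uhlenbeck process, $\dd\omega=-\omega\,\dd t+\sqrt2\,\dd\mathsf W$. We write $\EE$ for expectation over $(\omega,\sigma)$. Spatial translations are mixing for $\omega$, hence ergodic for $(\omega,\sigma)$.

Let $\bH$ be the Hilbert space of square integrable $\cH$-valued functions of $(\omega,\sigma)$. By composing with time shifts we view its elements as stationary processes. The operator
\[
K\xi(t):=\int_0^\infty\e^{-t'}\xi(t-t')\,\dd t'
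\]
is a contraction of $\bH$. For $v_N\in\cH$ and $\lambda\in\R$, by \eqref{eq:ck} the equation
\begin{equation}\label{eq:fixed}
\eta_N^\lambda=\Pi_N\big(\one_N\omega+\lambda v_N+KU_N'(\eta_N^\lambda)\big)
\end{equation}
has a unique solution in $\bH$, given by Picard iteration. This solution is adapted, and \eqref{eq:fixed} is the integrated form of the Langevin equation
\[
\dd\eta=\Pi_N\big(-\eta+U_N'(\eta)+\lambda v_N\big)\dd t+\sqrt2\,\Pi_N\dd\mathsf W .
\]
The potential is uniformly convex, so this finite-dimensional diffusion has a unique invariant law. Thus, given $\sigma$, the field $\eta_N^\lambda(0)$ has the law of $D\vr$ under $\nu_N$ tilted by $\e^{\lambda\la v_N,D\vr\ra}$.

\subsection{Two-scale convergence}
Let $\cS$ be the Hilbert space of square integrable $\R^{2\times2}$-valued functions of $(\omega,\sigma)$. We view its elements as fields which are stationary in space and time. Call $\xi\in L^2(\Omega;\cS)$ \emph{simple} if it is a finite sum $\sum_jg_j\otimes\xi_j$ with $g_j\in C_c^\infty(\Omega)$ and $\xi_j\in\cS$. For such $\xi$ define $[\xi]_N\in\bH$ by
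\[
[\xi]_N(t,x):=N^{-1}\sum_jg_j(x/N)\,\xi_j(t,x).
\]
Riemann sums give $\|[\xi]_N\|_{\bH}\to\|\xi\|$.

For $\xi_N\in\bH$ and $\xi\in L^2(\Omega;\cS)$ we write $\xi_N\ts\xi$ if for every $\eps>0$ there is a simple $\tilde\xi$ with
\[
\|\xi-\tilde\xi\|\le\eps,\qquad\limsup_N\|\xi_N-[\tilde\xi]_N\|_{\bH}\le\eps.
\]
This notion is linear, implies convergence of norms, and is stable under approximations which are uniform in $N$. For $\xi\in\cS$ one has $N^{-1}\one_N\xi\ts1\otimes\xi$.

For uniformly bounded operators we write $T_N\ts T$ if $\xi_N\ts\xi$ implies $T_N\xi_N\ts T\xi$. It suffices to check this for $\xi$ in a set with dense span, and for one sequence $\xi_N$ for each such $\xi$. The property passes to products. Clearly $K\ts K$.

Let $\Pi_\Omega$ be the orthogonal projection of $L^2(\Omega;\R^{2\times2})$ onto $\{\nabla^2u:u\in H_0^2(\Omega)\}$, where $\nabla^2$ is the continuum Hessian. Let $\Pi_\circ$ be the orthogonal projection of $\cS$ onto the closure of the fields $D\zeta$, with $\zeta$ scalar, stationary and square integrable. These fields have mean zero.

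\begin{lemma}\label{lem:Pi}
We have $\Pi_N\ts\Pi:=\Pi_\Omega\EE+\Pi_\circ$.
\end{lemma}
\begin{proof}
The following four families together have dense span. The operator $\Pi$ fixes the first two and kills the last two. Below $u,g\in C_c^\infty(\Omega)$ and $g_N:=g(\cdot/N)$.

\emph{(1) The fields $\nabla^2u$.} We have $D(Nu(\cdot/N))\ts\nabla^2u$, and the left side is fixed by $\Pi_N$ for large $N$.

\emph{(2) The fields $g\otimes D\zeta$.} The same argument applies to $D(N^{-1}g_N\zeta)\ts g\otimes D\zeta$.

\emph{(3) Deterministic $F$ with $\Pi_\Omega F=0$.} Extend $F$ by zero, and let $F_N(x)$ be $N^{-1}$ times its average on $(x+[0,1)^2)/N$. Then $F_N\ts F$. Choose $\vr_N\in\R^{\Lambda_N}$ with $\|D\vr_N\|\le1$ and $\|\Pi_NF_N\|=\la F_N,D\vr_N\ra$. By \eqref{eq:poincare} the step functions $N^{-1}\vr_N(\lfloor N\cdot\rfloor)$ and $ND\vr_N(\lfloor N\cdot\rfloor)$ are bounded in $L^2(\R^2)$. Any joint weak limit point has the form $(u_*,\nabla^2u_*)$, with $u_*\in H^2(\R^2)$ vanishing outside $\overline\Omega$. Since $\Omega$ is Lipschitz, $u_*\in H_0^2(\Omega)$. Hence every limit point of $\|\Pi_NF_N\|$ equals $\int F:\nabla^2u_*=0$.

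\emph{(4) The fields $g\otimes\xi$ with $\EE\xi=0$ and $\Pi_\circ\xi=0$.} Here $D^*\xi=0$ almost surely. Let $\vr\in\R^{\Lambda_N}$ with $\|D\vr\|\le1$, and put $\psi:=g_ND\vr-D(g_N\vr)$. Then
\[
\la D\vr,[g\otimes\xi]_N\ra=N^{-1}\la\psi,\xi\ra .
\]
The product rule and \eqref{eq:poincare} give $\|\psi\|\le C$ and $\|\nabla\psi\|\le C/N$. Let $\xi^{(n)}(x)$ be the average of $\xi$ on $B(x,n)$, and define $\psi^{(n)}$ likewise. Then $\la\psi,\xi\ra=\la\psi,\xi^{(n)}\ra+\la\psi-\psi^{(n)},\xi\ra$. Taking the supremum over $\vr$, we get for $n\le N$, with $C$ independent of $n$,
\[
\|\Pi_N[g\otimes\xi]_N\|\le\frac CN\|\xi^{(n)}\|_{\ell^2(B(0,CN))}+\frac{Cn}{N^2}\|\xi\|_{\ell^2(B(0,CN))}.
\]
So $\limsup_N\|\Pi_N[g\otimes\xi]_N\|_{\bH}\le C\|\xi^{(n)}\|_{\cS}$. This tends to zero as $n\to\infty$ by the mean ergodic theorem.
\end{proof}

We next pass to the limit in the potential. Consider the formal sum
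\[
U^k(\eta):=\sum_{z\in\Z^2}U_{k,z}(\eta)-\tfrac12\la\eta,(sDD^*)^{k+1}\eta\ra.
\]
Each entry of its gradient and of its Hessian is a finite sum. By Lemma~\ref{lem:structure}(c), for $\eta\in\cS$ they define an element $(U^k)'(\eta)\in\cS$ and a bounded operator $(U^k)''(\eta)$ on $\cS$.

\begin{lemma}\label{lem:U}
The series $U':=\sum_k(U^k)'$ defines a $\frac13$-Lipschitz map of $\cS$, and $U''(\eta):=\sum_k(U^k)''(\eta)$ has norm at most $\frac13$. If $\eta\in\cS$ and $N^{-1}\eta_N\ts1\otimes\eta$, then
\[
N^{-1}U_N'(\eta_N)\ts1\otimes U'(\eta),\qquad U_N''(\eta_N)\ts U''(\eta).
\]
Moreover $\|U''(\eta)p\|_{\cS}\le2\e^{-c/\beta}\|p\|$ for every constant matrix $p$.
\end{lemma}
\begin{proof}
The hypothesis means that $\|\eta_N-\one_N\eta\|_{\bH}=o(N)$. We first prove the two convergences for a fixed $k$.

For the gradient, \eqref{eq:ck} allows us to replace $\eta_N$ by $\one_N\eta$. The fields $(U_N^k)'(\one_N\eta)$ and $\one_N(U^k)'(\eta)$ differ only at the $O(N)$ sites within bounded distance of $\partial(N\Omega)$. At these sites both have bounded second moments. So their difference has norm $o(N)$.

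For the Hessian, take $g\in C_c^\infty(\Omega)$ and a bounded $\xi\in\cS$. For large $N$ the matrices $(U_N^k)''$ and $(U^k)''$ agree near the support of $g(\cdot/N)$. They have finite range, and their entries are bounded, local and Lipschitz. Therefore
\[
\big\|(U_N^k)''(\eta_N)[g\otimes\xi]_N-[g\otimes(U^k)''(\eta)\xi]_N\big\|_{\bH}\le\frac CN\big(\|\eta_N-\one_N\eta\|_{\bH}+1\big)\to0.
\]

Since norms converge, the bounds \eqref{eq:ck} pass to $(U^k)'$ and $(U^k)''$, and we may sum over $k$. In the same way the bound of Lemma~\ref{lem:structure}(a) passes to the Hessian of $\sum_zU_{k,z}$. The last claim follows because $D^*p=0$.
\end{proof}

\subsection{Identification of the limit}
\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Fix $g\in C_c^\infty(\Omega)$. Choose $v\in C_c^\infty(\R^2;\R^{2\times2})$ with $\sum_{i,j}\partial_i\partial_jv_{ij}=g$ near $\overline\Omega$, for instance by integrating $g$ twice in the first variable and cutting off. Let
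\[
v_N:=N^{-1}\one_Nv(\cdot/N),\qquad f_N:=\one_{\Lambda_N}D^*v_N .
\]
Then $v_N\ts v|_\Omega$ and $\la v_N,D\vr\ra=\la f_N,\vr\ra$ for $\vr\in\R^{\Lambda_N}$. Also
\begin{equation}\label{eq:fN}
f_N(x)=N^{-3}g(x/N)+O(N^{-4}),\qquad x\in\Lambda_N.
\end{equation}

\emph{Step 1: the local limit.} Let $\eta\in\cS$ be the unique solution of $\eta=\Pi_\circ(\omega+KU'(\eta))$. It does not depend on $\Omega$ or $g$. Constant matrices are orthogonal to Hessians of functions in $H_0^2(\Omega)$, so $\Pi(1\otimes\xi)=1\otimes\Pi_\circ\xi$ for $\xi\in\cS$. By Lemmas~\ref{lem:Pi} and~\ref{lem:U}, each Picard iterate of \eqref{eq:fixed} with $\lambda=0$, divided by $N$, converges to the corresponding iterate for $\eta$. The iterations converge geometrically, uniformly in $N$. Hence $N^{-1}\eta_N^0\ts1\otimes\eta$.

\emph{Step 2: the response to a tilt.} Fix $\lambda$ and put $w_N:=\eta_N^\lambda-\eta_N^0$. Then
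\begin{equation}\label{eq:w}
w_N=\Pi_N(\lambda v_N+K\sL_Nw_N),\qquad\sL_N:=\int_0^1U_N''(\eta_N^0+tw_N)\,\dd t .
\end{equation}
Since $\|\sL_N\|\le\frac13$, we have $\|w_N\|_{\bH}\le\frac32|\lambda|\|v_N\|\le C$, and the same bound holds conditionally on $\sigma$. Lemma~\ref{lem:U} now gives $\sL_N\ts\sL:=U''(\eta)$. We solve \eqref{eq:w} by its Neumann series and take the limit term by term. This yields $w_N\ts w$, where
\[
w=\Pi(\lambda v+K\sL w).
\]
Let $\bar w:=\EE w$. Separating the mean and using $\EE K=\EE$, we find
\[
w=\bar w+\Pi_\circ K\sL w,\qquad\bar w=\Pi_\Omega\big(\lambda v+\EE[\sL w]\big).
\]
The first equation gives $\EE[\sL w]=\sB\bar w$, where $\sB$ is the linear map of $\R^{2\times2}$ defined by
\[
\sB p:=\EE\big[(I-\sL\Pi_\circ K)^{-1}\sL p\big].
\]
This map depends only on $\beta$, and $\|\sB\|\le3\e^{-c/\beta}$ by Lemma~\ref{lem:U}. Define
\[
q_\beta(\xi):=(\xi\xi^T):(I-\sB)(\xi\xi^T),\qquad \xi\in\R^2 .
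\]
After adjusting $c$ and $\beta_0$, this form is positive and satisfies the upper bound in \eqref{eq:qbounds}. The second equation says that $\bar w=\nabla^2u$, where $u\in H_0^2(\Omega)$ and
\[
\int\nabla^2\zeta:(I-\sB)\nabla^2u=\lambda\int\nabla^2\zeta:v=\lambda\int\zeta g\qquad\text{for all }\zeta\in H_0^2(\Omega).
\]
By Plancherel's theorem the left side is the bilinear form of $\cE_{q_\beta}$. Therefore
\begin{equation}\label{eq:response}
\int v:\bar w=\int gu=\lambda\,\Sigma_{q_\beta}(g).
\end{equation}

\emph{Step 3: Gaussianity.} Let $\Psi_N(\lambda):=\log\int\e^{\lambda\la f_N,\vr\ra}\dd\nu_N$, which is a function of $\sigma$. Since $\nu_N$ is even,
\[
\Psi_N'(\lambda)=\EE\big[\la v_N,w_N(0)\ra\,\big|\,\sigma\big],\qquad|\Psi_N'(\lambda)|\le\tfrac32|\lambda|\|v_N\|^2.
\]
For simple $\xi$ the mean ergodic theorem gives $\la v_N,[\xi]_N(0)\ra\to\int v:\EE\xi$ in $L^2$. By approximation the same holds for $w_N\ts w$. Using \eqref{eq:response} and integrating in $\lambda$, we see that $\Psi_N(\lambda)\to\frac12\lambda^2\Sigma_{q_\beta}(g)$ boundedly and in probability. So under the averaged measure $\EE\nu_N$ the Laplace transform of $\la f_N,\vr\ra$ converges to that of $\mathcal N(0,\Sigma_{q_\beta}(g))$.

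Apply \eqref{eq:close} to $\Phi(\vr)=\e^{\mathrm it\la f_N,\vr\ra}$ and average over $\sigma$. By \eqref{eq:fN} the error is $O(1/N)$. Hence $\la f_N,\delta m\ra$ has the same Gaussian limit. Lemmas~\ref{lem:G} and~\ref{lem:dom} give $\E_{\Lambda_N}|\delta m_x|\le CN$. So, by \eqref{eq:fN} again, $\int gh_N-\la f_N,\delta m\ra\to0$ in $L^1$.

\emph{Step 4: tightness.} By \eqref{eq:incr} and Lemma~\ref{lem:dom}, for all $\alpha<1$ and $n\ge1$,
\begin{equation}\label{eq:kolm}
\E_{\Lambda_N}|h_N(x)-h_N(y)|^n\le C|x-y|^{\alpha n}.
\end{equation}
This holds first on $N^{-1}\Z^2$ and then, by interpolation, on $\R^2$. Also $h_N$ vanishes at distance more than $2/N$ from $\Omega$. Kolmogorov's criterion gives tightness in every H\"older norm of exponent less than one. By Step 3, every limit point has the law of $h^{q_\beta}$.

\emph{Step 5: properties of $q_\beta$.} Lemma~\ref{lem:Pi} gives
\[
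\la f_N,G_{\Lambda_N}f_N\ra=\|\Pi_Nv_N\|^2\to\|\Pi_\Omega v\|^2=\Sigma_{q_0}(g).
\]
By Lemma~\ref{lem:dom} and Fatou's lemma, $\Sigma_{q_\beta}\le(1-\e^{-2\pi^2/\beta})\Sigma_{q_0}$. Inverting the Legendre transform in \eqref{eq:plate} gives $\cE_{q_\beta}\ge(1+\e^{-2\pi^2/\beta})\cE_{q_0}$ on $H_0^2(\Omega)$. For $u\in C_c^\infty(\Omega)$ and any quartic form $q$,
\begin{equation}\label{eq:symbol}
n^{-4}\cE_q\big(u(x)\cos(n\xi\cdot x)\big)\to\tfrac12q(\xi)\int u^2\qquad(n\to\infty).
\end{equation}
This proves the lower bound in \eqref{eq:qbounds}.

Finally let $\Omega$ be the unit disc. The law of $h_N$ is then invariant under the symmetries of the square. Hence so are $\Sigma_{q_\beta}$, $\cE_{q_\beta}$ and, by \eqref{eq:symbol}, $q_\beta$. An invariant quartic form is a combination of $q_0$ and $\xi_1^2\xi_2^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:max}}\label{sec:max}
\begin{proof}[Proof of Theorem~\ref{thm:max}]
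The rescaled maximum equals $\max h_N$, so it converges in law by Theorem~\ref{thm:limit}. Kolmogorov's criterion and \eqref{eq:kolm} bound every moment of $\|h_N\|_\infty$ uniformly in $N$. Hence the moments converge too. By \eqref{eq:qbounds}, the covariance of $h^{q_\beta}$ is at most $(1+\e^{-2\pi^2/\beta})^{-1}$ times that of $h^{q_0}$ as a quadratic form. The same then holds for the variances of increments, and the Sudakov--Fernique inequality gives the last claim.
\end{proof}

\section{Removal of the integer constraint and proof of Theorem~\ref{thm:convex}}\label{sec:rg}
Fix an admissible $\Lambda$ and a grid $\sigma$. We use two absolute constants: a small $\rho\le\frac12$, chosen in Lemma~\ref{lem:average}, and a large $\kappa\ge4$, chosen in Lemma~\ref{lem:step}. The threshold $\beta_0$ is chosen last.

\subsection{Interactions}
The \emph{$k$-blocks} are the squares $z+\{0,\dots,r_k-1\}^2$ with $z\in\sigma_k$. Two blocks are adjacent if they touch along a side or at a corner. A \emph{$k$-polymer} $X$ is a finite connected union of $k$-blocks, and $|X|$ is its number of blocks. Let $z_X$ be its first site in lexicographic order. Its \emph{halo} $X^+$ is the union of the $k$-blocks within $31$ steps of $X$. Thus $|X^+|\le M|X|$.

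We call $X$ \emph{small} if $|X|\le9$, and \emph{large} otherwise. For small $X$,
\[
X\subset B(z_X,9r_k),\qquad B(z_X,31r_k)\subset X^+\subset B(z_X,41r_k).
\]
A small polymer is \emph{interior} if $X^+\subset\Lambda$.

We work on the complex strips
\[
\mathbb S_k:=\{\vr\in\mathbb C^\Lambda:\ \|\operatorname{Im}\vr\|<\rho(1+2^{-k})\},\qquad|F|_k:=\sup_{\mathbb S_k}|F|.
\]
A function $F$ is \emph{periodic} if $F(\vr+\delta p|_\Lambda)=F(\vr)$ for every affine function $p$ with integer coefficients.

A \emph{$k$-interaction} is a family $W=(W_X)$, indexed by the $k$-polymers which meet $\Lambda$, with finitely many nonzero members. Each $W_X$ is required to be bounded and holomorphic on $\mathbb S_k$, real on $\R^\Lambda$, even and periodic, and to depend only on the coordinates in $X$. Its norm is
\[
\|W\|_k:=\sup_{B}\sum_{X\supset B}\e^{\kappa|X|}|W_X|_k,
\]
where $B$ runs over the $k$-blocks.

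We will construct $k$-interactions $W^k$ and functions $V^k$ by induction, in such a way that
\begin{equation}\label{eq:induction}
\|W^k\|_k\le\eps_k:=\ell^{-7k}\eps_0,\qquad\eps_0:=\e^{-\pi^2s/\beta}.
\end{equation}
They define probability measures on $\R^\Lambda$ by
\begin{equation}\label{eq:muk}
\mu_k(\dd\vr)\propto\exp\Big(-\tfrac12\la\vr,\widetilde A\vr\ra+\sum_{j<k}V^j(\vr)+\sum_XW^k_X(\vr)\Big)\dd\vr .
\end{equation}
Throughout, $\Phi$ is as in Theorem~\ref{thm:convex} and $L_x:=\|\partial_x\Phi\|_\infty$.

\subsection{The first scale}
Give $(\vr,m)\in\R^\Lambda\times\Z^\Lambda$ the weight
\[
\exp\Big(-\tfrac12\la\vr,\widetilde A\vr\ra-\tfrac1{2s}\|\delta m-\vr\|^2\Big).
\]
Since $\widetilde A^{-1}+sI=G_\Lambda$, the marginal law of $m$ is $\prob_\Lambda$. By Poisson summation the marginal law of $\vr$ is $\mu_0$, where the only nonzero members of $W^0$ are
\[
W^0_{\{x\}}(\vr):=\log\Big(1+2\sum_{n\ge1}\e^{-2\pi^2sn^2/\beta}\cos(2\pi n\vr_x/\delta)\Big),\qquad x\in\Lambda .
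\]
On $\mathbb S_0$ the cosine is at most $\e^{2\pi n/\delta}$ in modulus. So \eqref{eq:induction} holds for $k=0$ when $\beta_0$ is small. Given $\vr$, the variable $\delta m_x$ has weights $\e^{-(t-\vr_x)^2/2s}$ on $t\in\delta\Z$. Its mean distance from $\vr_x$ is at most $C$. Hence
\begin{equation}\label{eq:first}
\Big|\E_\Lambda[\Phi(\delta m)]-\int\Phi\,\dd\mu_0\Big|\le C\sum_xL_x .
\end{equation}

\subsection{The convex part}
From now on suppose that $W^0,\dots,W^k$ satisfy \eqref{eq:induction}, and write $r:=r_k$. For a small $k$-polymer $X$ and $u\in\R^3$ let
\[
p_u(y):=u_0+(u_1,u_2)\cdot(y-z_X).
\]
For small $X$ define
\[
V_X^k(\vr):=\begin{cases}\displaystyle\delta^{-3}\int_{[0,\delta]^3}W_X^k(\vr+p_u|_\Lambda)\,\dd u&\text{if $X$ is interior},\\[2mm] W_X^k(\vr)&\text{otherwise.}\end{cases}
\]
For large $X$ put $V_X^k:=0$. Let
\[
V^k:=\sum_XV_X^k,\qquad F_X:=W_X^k-V_X^k.
\]
Then $F=(F_X)$ is a $k$-interaction with $\|F\|_k\le2\eps_k$. If $X$ is interior, periodicity shows that $V_X^k$ is invariant under adding any real affine function. It also shows that $u\mapsto F_X(\vr+p_u|_\Lambda)$ is $\delta\Z^3$-periodic with mean zero. If $X$ is small but not interior, then $F_X=0$.

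\begin{lemma}\label{lem:extract}
On $\R^\Lambda$ we have $V^k(\vr)=U_{k,\Lambda}(D\vr)$, where $U_{k,\Lambda}$ satisfies (a) and (b) of Lemma~\ref{lem:structure}. Moreover, for $\vr\in\mathbb S_{k+1}$ and $\psi_1,\psi_2\in\R^\Lambda$,
\begin{equation}\label{eq:Vhess}
|(V^k)''(\vr)[\psi_1,\psi_2]|\le C2^{-k}\eps_0\|D\psi_1\|\|D\psi_2\|.
\end{equation}
\end{lemma}
\begin{proof}
Let $X$ be small. We choose a base point $z$. If $X$ is interior, take $z=z_X$. Otherwise admissibility gives $z\in B(z_X,42r)$ with $z+\{0,1\}^2\subset\Lambda^c$.

Join $z$ to $y\in X$ by a path which is first horizontal and then vertical. Summing differences twice along this path gives
\[
\psi(y)-\psi(z)-\nabla\psi(z)\cdot(y-z)=(R_XD\psi)(y),\qquad y\in X\cap\Lambda .
\]
Here $(R_X\eta)(y)$ is a signed sum of at most $Cr^2$ entries of $\eta$ at sites of the path. We set $R_X\eta=0$ outside $X\cap\Lambda$. Then
\[
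\|R_X\eta\|\le Cr^3\|\eta\|_{\ell^2(B(z_X,42r))}.
\]
For interior $X$, the affine function that was subtracted does not affect $V_X^k$. For the other small $X$ it is zero. In both cases $U_X(\eta):=V_X^k(R_X\eta)$ satisfies $U_X(D\vr)=V_X^k(\vr)$ for real $\vr$. For the same reason, on the whole strip,
\[
(V_X^k)''(\vr)[\psi_1,\psi_2]=(V_X^k)''(\vr)[R_XD\psi_1,R_XD\psi_2].
\]

The strip $\mathbb S_k$ contains the complex $\ell^2$ ball of radius $\rho2^{-k-1}$ around each point of $\mathbb S_{k+1}$. By Cauchy's estimate, the derivative of $V_X^k$ of order $j\le3$ has norm at most $C2^{jk}\eps_k$ on $\mathbb S_{k+1}$. Each site lies in $B(z_X,42r)$ for at most $C$ small polymers. Summing over $X$ and using the Cauchy--Schwarz inequality gives \eqref{eq:Vhess}, because
\[
4^kr^6\eps_k=(4/\ell)^k\eps_0\le2^{-k}\eps_0.
\]
Finally put $U_{k,\Lambda,z}:=\sum_{X\text{ small}:\,z_X=z}U_X$. The same estimates give (a) and (b).
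\end{proof}

\subsection{Averaging over spin waves}
Put
\[
H(\vr):=\tfrac12\la\vr,\widetilde A\vr\ra-\sum_{j\le k}V^j(\vr),
\]
with the quadratic form extended holomorphically. Then $\mu_k\propto\exp(-H+\sum_XF_X)\,\dd\vr$. If $\beta_0$ is small, \eqref{eq:Vhess} gives
\begin{equation}\label{eq:H}
|H''[\psi_1,\psi_2]|\le2\|D\psi_1\|\|D\psi_2\|\ \text{ on }\mathbb S_{k+1},\qquad
H''[\psi,\psi]\ge\tfrac12\|D\psi\|^2\ \text{ on }\R^\Lambda .
\end{equation}

Fix a smooth function $\chi_0$ on $\R^2$ which equals $1$ on $[-11,11]^2$ and vanishes outside $[-20,20]^2$. For an interior polymer $X$ let $\chi(y):=\chi_0((y-z_X)/r)$, and define
\[
\theta_u:=(I-s\Delta^2)(\chi p_u),\qquad\cF_X:=\{\theta_u:u\in\R^3\}.
\]
These functions are supported in $B(z_X,22r)\subset\Lambda$. They satisfy
\begin{equation}\label{eq:wave}
\theta_u=p_u\ \text{ on }X,\qquad\widetilde A\theta_u=\Delta^2(\chi p_u),\qquad\|D\theta_u\|\le C\|u\|.
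\end{equation}
The last bound holds because $D(\chi p_u)$ is $O(\|u\|/r)$ on $O(r^2)$ sites. Its uniformity in $r$ is special to dimension two.

We give the three-dimensional space $\cF_X$ the Euclidean norm $|\theta|:=\|D\theta\|$ and the corresponding Lebesgue measure. Define
\[
E_XF(\vr):=\frac{\int_{\cF_X}F(\vr+\theta)\,\e^{-H(\vr+\theta)}\,\dd\theta}{\int_{\cF_X}\e^{-H(\vr+\theta)}\,\dd\theta}.
\]
On $\R^\Lambda$ this is the conditional expectation for the measure $\e^{-H}\dd\vr$, given $\vr$ modulo $\cF_X$.

\begin{lemma}\label{lem:average}
Let $\rho$ be a sufficiently small absolute constant and let $X$ be interior. Then $E_XF_X$ is holomorphic on $\mathbb S_{k+1}$, real on $\R^\Lambda$, even and periodic. It depends only on the coordinates in $X^+$, and
\[
|E_XF_X|_{k+1}\le C\delta\,|F_X|_k .
\]
\end{lemma}
\begin{proof}
Write $\vr=\vr_0+\mathrm i\psi\in\mathbb S_{k+1}$. Translating $\vr$ by an element of $\cF_X$ changes neither integral. So we may assume that $\theta\mapsto H(\vr_0+\theta)$ is minimal at $0$. Put
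\[
g_0(\theta):=H(\vr_0+\theta)-H(\vr_0),\qquad g(\theta):=H(\vr+\theta)-H(\vr).
\]
Since $\|D\psi\|\le16\rho$, the bounds \eqref{eq:H} give
\begin{equation}\label{eq:g}
\tfrac14|\theta|^2\le g_0(\theta)\le|\theta|^2,\qquad|g(\theta)-g_0(\theta)|\le32\rho|\theta|,\qquad|\nabla g(\theta)|\le C(1+|\theta|).
\end{equation}
Choose $\rho$ so small that
\[
\int_{\R^3}\e^{-|\theta|^2/4}\big(\e^{32\rho|\theta|}-1\big)\dd\theta\le\frac12\int_{\R^3}\e^{-|\theta|^2}\dd\theta.
\]
Then
\[
\Big|\int\e^{-g}\,\dd\theta\Big|\ge c,\qquad\int|\nabla\e^{-g}|\,\dd\theta\le C.
\]
In particular $E_XF_X$ is well defined and holomorphic.

By the first property in \eqref{eq:wave}, the average of $F_X(\vr+\theta-\theta_u)$ over $u\in[0,\delta]^3$ is zero for every $\theta$. A change of variables then gives
\[
\int F_X(\vr+\theta)\e^{-g(\theta)}\dd\theta=\delta^{-3}\int_{[0,\delta]^3}\int F_X(\vr+\theta)\big(\e^{-g(\theta)}-\e^{-g(\theta+\theta_u)}\big)\dd\theta\,\dd u .
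\]
Here $|\theta_u|\le C\delta$. So the right side is at most $C\delta|F_X|_k$ in modulus, which proves the bound.

The function $g(\theta_u)$ depends on $\vr$ in only two ways. One is through $\la\vr,\Delta^2(\chi p_u)\ra$. The other is through the terms $V_Y^j$, $j\le k$, whose polymer $Y$ meets $B(z_X,22r)$. Such polymers are small, so they lie in $B(z_X,31r)\subset X^+$. This proves locality. Periodicity follows because the $V_Y^j$ are periodic and $\Delta^2(\chi p_u)$ is orthogonal to affine functions. Evenness and reality are clear.
\end{proof}

\subsection{The next scale}
We would like to replace each interior $F_X$ by $E_XF_X$. This is harmless only if no other term of $F$ is nearby, so we first expand the exponential.

An \emph{animal} $\gamma$ is a nonempty set of polymers with $F_X\ne0$ whose halos have a connected intersection graph. Let
\[
\supp\gamma:=\bigcup_{X\in\gamma}X^+,\qquad n(\gamma):=\sum_{X\in\gamma}|X|.
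\]
Two animals are \emph{compatible} if their supports are disjoint. For $t\in[0,1]$ define
\[
w_t(\gamma):=\begin{cases}\e^{F_X}-1-t(F_X-E_XF_X)&\text{if $\gamma=\{X\}$ with $X$ interior},\\ \prod_{X\in\gamma}(\e^{F_X}-1)&\text{otherwise.}\end{cases}
\]
This weight depends only on the coordinates in $\supp\gamma$. Let $\Xi_t$ be the sum of $\prod w_t(\gamma)$ over all sets of pairwise compatible animals. Expanding $\prod_X(1+(\e^{F_X}-1))$ shows that
\[
\Xi_0=\exp\Big(\sum_XF_X\Big).
\]
To take the logarithm of $\Xi_1$ we use the criterion of \citet{KP}, in the form given by \citet[Proposition~5.3 and Theorem~5.4]{FV}.

\begin{fact}\label{fact:KP}
Let $\bar w\ge0$ be weights such that, for every $\gamma$, the sum of $\bar w(\gamma')\e^{n(\gamma')}$ over the $\gamma'$ incompatible with $\gamma$ is at most $n(\gamma)$. Then for complex weights with $|w|\le\bar w$ the partition function equals
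\[
\exp\Big(\sum_{j\ge1}\sum_{\gamma_1,\dots,\gamma_j}\phi^T(\gamma_1,\dots,\gamma_j)\prod_iw(\gamma_i)\Big).
\]
The real coefficient $\phi^T$ depends only on the incompatibility graph of the tuple. It vanishes unless this graph is connected, in which case the tuple is called a \emph{cluster}. The sum of $|\phi^T|\prod_i\bar w(\gamma_i)$ over the clusters containing a given $\gamma$ is at most $\bar w(\gamma)\e^{n(\gamma)}$.
\end{fact}

The support of a cluster is the union of the supports of its animals. Its \emph{closure} is the union of the $(k+1)$-blocks which meet the support. We define $W_Y^{k+1}$ as the sum of $\phi^T\prod_iw_1(\gamma_i)$ over the clusters with closure $Y$. For interior $X$, let $\Xi_t^X$ be the partition function of the animals whose support avoids $X^+$.

\begin{lemma}\label{lem:step}
For suitable absolute constants $\kappa$ and $\beta_0$, the family $W^{k+1}$ is a $(k+1)$-interaction with $\|W^{k+1}\|_{k+1}\le\eps_{k+1}$, and $\Xi_1=\exp(\sum_YW_Y^{k+1})$. Moreover $0<\Xi_t^X\le\e^9\,\Xi_t$ on $\R^\Lambda$.
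\end{lemma}
\begin{proof}
We replace $F$ by $zF$, keeping $H$ and the operators $E_X$ fixed. Here $z$ is complex and $|z|\le R:=(4M^2\eps_k)^{-1}$. We take $\beta_0$ so small that $R\ge2$, and that $C\delta\le1$ in Lemma~\ref{lem:average}. Then
\[
|w_t(\gamma)|_{k+1}\le\prod_{X\in\gamma}2R|F_X|_k .
\]

\emph{Convergence.} Put $y(X):=2R|F_X|_k\,\e^{(1+\kappa/2)|X|}$. Since $\kappa\ge4$, for every $k$-block $B$,
\begin{equation}\label{eq:y}
\sum_{X:\,X^+\supset B}y(X)\e^{|X|}\le2RM\|F\|_k\le\frac1M .
\end{equation}
We claim that
\[
\sum_{\gamma\ni X}\prod_{X'\in\gamma}y(X')\le y(X)\e^{|X|}.
\]
Use induction on the maximal number of polymers allowed in $\gamma$. Removing $X$ splits $\gamma$ into animals, each containing a polymer whose halo meets $X^+$. By the induction hypothesis and \eqref{eq:y}, the sum is at most $y(X)\exp(|X^+|/M)$. This proves the claim.

Let $\bar w(\gamma):=\e^{\kappa n(\gamma)/2}\prod_{X\in\gamma}2R|F_X|_k$. The claim and \eqref{eq:y} give
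\[
\sum_{\gamma:\,\supp\gamma\supset B}\bar w(\gamma)\e^{n(\gamma)}\le\frac1M.
\]
As $|\supp\gamma|\le Mn(\gamma)$, Fact~\ref{fact:KP} applies. It yields
\begin{equation}\label{eq:clusters}
\sum_{\text{clusters with support}\,\supset B}|\phi^T|\prod_i\e^{\kappa n(\gamma_i)/2}|w_t(\gamma_i)|_{k+1}\le\frac1M .
\end{equation}
For $z=1$ this proves the formula for $\Xi_1$. Together with Lemma~\ref{lem:average} it shows that $W^{k+1}$ is a $(k+1)$-interaction. On $\R^\Lambda$ it also shows that $\Xi_t$ and $\Xi_t^X$ are positive, and that $|\log\Xi_t-\log\Xi_t^X|\le|X^+|/M\le9$.

\emph{Change of scale.} A connected union of $n$ $k$-blocks is covered by a path of at most $2n$ adjacent blocks. Any $\ell$ consecutive blocks of the path meet at most four $(k+1)$-blocks. Since $\ell=16M$, the closure $Y$ of a cluster satisfies
\begin{equation}\label{eq:closure}
|Y|\le4+\frac{8M}{\ell}\sum_in(\gamma_i)=4+\frac12\sum_in(\gamma_i).
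\end{equation}
A $(k+1)$-block contains $\ell^2$ $k$-blocks. So \eqref{eq:clusters} gives $\|W^{k+1}(z)\|_{k+1}\le\ell^2\e^{4\kappa}$ for $|z|\le R$.

The map $z\mapsto W^{k+1}(z)$ is holomorphic and vanishes at $0$. Let $\dot W$ be its derivative at $0$. Cauchy's estimate gives
\[
\|W^{k+1}(1)-\dot W\|_{k+1}\le2\ell^2\e^{4\kappa}R^{-2}=32\ell^2M^4\e^{4\kappa}\eps_k^2 .
\]

\emph{The linear part.} Only clusters made of a single animal $\{X\}$ contribute to $\dot W$. The contribution is $E_XF_X$ if $X$ is interior and $F_X$ if $X$ is large. In the first case we use Lemma~\ref{lem:average} and $|Y|\le4+|X|$. In the second case $|X|\ge10$, so \eqref{eq:closure} gives $|Y|\le|X|-1$. Hence
\[
\|\dot W\|_{k+1}\le\ell^2M\big(C\delta\e^{4\kappa}+\e^{-\kappa}\big)\|F\|_k.
\]
Altogether
\[
\|W^{k+1}\|_{k+1}\le\big(2\ell^2M\e^{-\kappa}+C\e^{4\kappa}(\delta+\eps_0)\big)\eps_k .
\]
Choose $\kappa$ so that the first term in the bracket is at most $\frac12\ell^{-7}$. Then choose $\beta_0$ so that the second is too. Neither choice depends on $k$, $\Lambda$ or $\sigma$.
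\end{proof}

This completes the induction \eqref{eq:induction}. It remains to see how much the measure has moved.

\begin{lemma}\label{lem:move}
We have $\big|\int\Phi\,\dd\mu_{k+1}-\int\Phi\,\dd\mu_k\big|\le Cr_k^2\eps_k\sum_xL_x$.
\end{lemma}
\begin{proof}
The measures $\mu_k$ and $\mu_{k+1}$ have densities proportional to $\Xi_0\e^{-H}$ and $\Xi_1\e^{-H}$. Also
\[
\partial_t\Xi_t=-\sum_{X\text{ interior}}(F_X-E_XF_X)\,\Xi_t^X .
\]
The function $\Xi_t^X$ does not depend on the coordinates in $X^+$, so it is constant along $\cF_X$. Therefore
\begin{equation}\label{eq:dt}
\frac{\dd}{\dd t}\int\Phi\,\Xi_t\e^{-H}\dd\vr=-\sum_{X\text{ interior}}\int\big(E_X(\Phi F_X)-E_X\Phi\,E_XF_X\big)\,\Xi_t^X\e^{-H}\dd\vr .
\end{equation}
Taking $\Phi=1$ shows that the total mass does not depend on $t$.

By \eqref{eq:poincare}, every $\theta\in\cF_X$ satisfies $\|\theta\|_\infty\le Cr^2|\theta|$. So $\Phi$ is Lipschitz along $\cF_X$, with constant $Cr^2\sum_{x\in X^+}L_x$. By \eqref{eq:g}, under $E_X$ the mean distance from the minimiser of $H$ on $\vr+\cF_X$ is at most $C$. The conditional covariance in \eqref{eq:dt} is therefore at most $Cr^2|F_X|_k\sum_{x\in X^+}L_x$ in modulus. To conclude, use $0<\Xi_t^X\le\e^9\Xi_t$ and $\sum_{X:\,X^+\ni x}|F_X|_k\le2M\eps_k$.
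\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex} and Lemma~\ref{lem:structure}]
Every polymer in an interaction meets $\Lambda$. Hence $|V^k|$ and $|\sum_XW_X^k|$ are at most $\eps_k$ times the number of sites of $\Lambda$. So $V:=\sum_kV^k$ converges uniformly, and the measures \eqref{eq:muk} converge to $\nu$ in total variation. Adding \eqref{eq:first} and the bounds of Lemma~\ref{lem:move} gives \eqref{eq:close}, since $\sum_kr_k^2\eps_k\le C$. Lemma~\ref{lem:extract} gives the regularity of $V$, the bound on $V''$, and properties (a) and (b).

It remains to check (c). By construction, $W_Y^{k+1}$ is determined by the functions $W_X^j$ with $j\le k$ and $X\subset Y$, together with the knowledge of which of these $X$ are interior. Indeed, by \eqref{eq:wave} the Gaussian part of $E_X$ does not involve $\Lambda$. For these polymers $X^+\subset Y^+$. It follows by induction that $W_X^k$ depends on $\Lambda$ only through $\Lambda\cap X^+$, and on $\sigma$ only through $\sigma_k$.

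If $B(z,42r_k)\subset\Lambda$, then every small $X$ with $z_X=z$ has $X^+\subset\Lambda$. So $U_{k,\Lambda,z}$ does not depend on $\Lambda$. Every operation used to define it commutes with translations, and (c) follows.
\end{proof}

\end{document}
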